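\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\uF}{\underline F}
\newcommand{\dual}{^\vee}
\newcommand{\dc}{\overset{*}{\leftrightarrow}}

\begin{document}

\title{A Massless Phase for Five-State Spins}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Planar ferromagnets with spins in $\ZZ/n$ are predicted to admit a massless phase, between the ordered and disordered ones, as soon as $n\ge5$. Fr\"ohlich and Spencer proved its existence for large $n$. We reach the predicted threshold. For every $n\ge5$ we exhibit an open set of strictly positive interactions on the triangular lattice for which no symmetry is broken and the susceptibility is infinite. The set is cut out by finitely many inequalities on the Boltzmann weight and on its Kramers-Wannier dual, and these inequalities are compatible precisely when $n\ge5$. The proof uses disorder operators for the reflections of $\ZZ/n$. It needs no expansion, no Ginibre or FKG inequality, and no comparison with a model of continuous spins.
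\end{abstract}
\maketitle

Kramers and Wannier located the critical point of the Ising model by assuming that there is only one: duality exchanges order with disorder, so a unique transition must be self-dual. For spins in the cyclic group $\ZZ/n$ the assumption was challenged in the late 1970s \cite{JKKN,EPS,C}. For $n\ge5$, and not before, the transition should be able to split in two. The ordered and disordered phases are then separated by a \emph{massless} phase, in which correlations tend to zero but do so slowly. Criticality would hold on an open set of couplings, although the spins take finitely many values and no configuration is forbidden.

Fr\"ohlich and Spencer \cite{FS} proved that such a phase exists when $n$ is sufficiently large. One may also deduce it, following \cite{EPS}, from the Berezinskii-Kosterlitz-Thouless transition of circle-valued spins, which now has percolation proofs with explicit constants \cite{La,AHPS,EL} and is understood in considerable detail \cite{O}. The value of $n$ obtained this way is only as good as the bound on the transition temperature; the square lattice bound of \cite{AHPS} gives $n\ge14$. We know of no earlier proof that five states suffice for any strictly positive weight.\footnote{Positivity matters. An integer-valued Lipschitz function on the triangular lattice can be recorded modulo $n$ for any $n\ge4$, and it has a rough phase \cite{GL}. But that model forbids vortices outright, and the threshold $n=5$ comes from their competition with the discreteness of the spins.}

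Freed and Teleman \cite{FT} organize finite-group ferromagnets into a moduli space of weights which are nonnegative together with their Fourier transforms. Duality acts on this space, and it becomes exact on a closed surface once the model is coupled to background bundles. They propose a description of the gapped phases by subgroups \cite[\S5]{FT}, and they notice that the moduli space for $n=5$ has extreme points belonging to no subgroup \cite[\S4.1]{FT}. We adopt their point of view, with the weight placed on triangles instead of edges, and study the part of the moduli space which is not gapped. Our results are these.

\begin{enumerate}
\item We give a finite list of inequalities on the weight which rules out symmetry breaking (\S\ref{sec:order}).
\item We show that the same inequalities, imposed on the \emph{dual} weight, rule out summable correlations (\S\ref{sec:disorder}).
\item We show that the two lists can be satisfied simultaneously if and only if $n\ge5$ (\S\ref{sec:examples}). Hence there is a massless phase for every $n\ge5$, stable under all small perturbations of the weight which keep its symmetries. For $n=5$ it is also realized by pair interactions on a planar lattice.
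\end{enumerate}

The statements are collected in \S\ref{sec:summary}, together with what we leave open. In \S\ref{sec:backgrounds} we set up disorder operators, duality and reflection positivity, and in \S\ref{sec:clusters} we attach a percolation process to each reflection of $\ZZ/n$. The last three sections prove the three results in turn.

Several ideas are borrowed. The percolation processes are versions of the embedded Ising clusters of Wolff \cite{W} and Edwards-Sokal \cite{ES}; for their use in proving slow decay see \cite{A}. Lammers \cite{La} proved delocalization of height functions by making two percolations block each other on a trivalent graph. Glazman and Lammers \cite{GL} found the sharp form of this argument for Lipschitz functions, using a representation on alternate triangles which they attribute to Harel and Spinka. Our Lemma~\ref{lem:coupling} extends their coupling to $\ZZ/n$-valued spins with vortices. Those papers conclude with the FKG inequality. We substitute the incompatibility of order and disorder parameters, familiar for quantum spin chains \cite{Le}. Duality for weights on alternate triangles is classical for the Potts model \cite{WL}.

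\section{Summary of the paper}\label{sec:summary}

\subsection*{The models}
Fix $n\ge3$, and set $A=\ZZ/n$ and $\zeta=e^{2\pi i/n}$. Let $D$ be the dihedral group of maps $s\mapsto\pm s+b$ of $A$. For $a\in\frac12\ZZ$ put
\[
 r_a(s)=2a-s,\qquad f_a(s)=\sin\frac{2\pi(s-a)}n ,
\]
so that $f_a\circ r_a=-f_a$. The two \emph{sides} of the reflection $r_a$ are $\{f_a>0\}$ and $\{f_a<0\}$. Its fixed points lie on neither side.

The \emph{sites} are the points of the triangular lattice generated by $(1,0)$ and $(\frac12,\frac{\sqrt3}2)$. We call the upward pointing triangles \emph{cells} and the downward pointing ones \emph{faces}. A \emph{weight} is a function $F\colon A^3\to\RR^{>0}$ invariant under permutations and under the diagonal action of $D$. A configuration assigns a spin $s_x\in A$ to each site. Its Boltzmann weight is the product, over all cells, of $F$ evaluated on the three corner spins.

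A \emph{periodic state} is a local limit of the resulting probability measures on a sequence of tori $\RR^2/(L\ZZ\times\sqrt3L'\ZZ)$ with $L,L'\to\infty$. Periodic states exist by compactness. They are Gibbs states, invariant under translations and under $D$. The two-point function of such a state $\mu$ is
\[
 G(x)=\mu\bigl(\zeta^{s_0-s_x}\bigr).
\]

\subsection*{The dual weight}
The group $A^3/A$ of triples modulo the diagonal has a perfect alternating pairing $[s,t]=s_1(t_2-t_3)+s_2(t_3-t_1)+s_3(t_1-t_2)$. Define
\begin{equation}\label{eq:dual}
 F\dual(t)=\frac1n\sum_{s\in A^3/A}F(s)\,\zeta^{[s,t]} .
\end{equation}
The function $F\dual$ is real, has the same symmetries as $F$, and satisfies $F^{\vee\vee}=F$. It is a weight if it is positive.

\subsection*{The criterion}
For $s\in A^3$ let $\uF_a(s)$ be the least value of $F$ on the triples obtained by applying $r_a$ to any subset of the entries of $s$, the empty subset included. Call a triple \emph{contested} if up to order it is
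\begin{equation}\label{eq:contested}
 (0,0,b)\ \text{ with } b\in A,\qquad\text{or}\qquad (0,-a,b)\ \text{ with integers } 1\le a,b\le \tfrac n2-1 .
\end{equation}

\begin{definition}\label{def:supple}
A weight $F$ is \emph{supple} if:
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item for every reflection $r$, all $s_1,s_2$ on the same side of $r$, and all $s_3$,
\[
 F(s_1,s_2,s_3)+F(rs_1,rs_2,s_3)>F(rs_1,s_2,s_3)+F(s_1,rs_2,s_3);
\]
\item the matrix $\bigl(F(0,a,b)\bigr)_{a,b\in A}$ is positive definite;
\item $\uF_{1/2}(s)+\uF_{-1/2}(s)>F(s)$ for every contested triple $s$.
\end{enumerate}
Let $\mathcal U_n$ be the set of $F$ such that both $F$ and $F\dual$ are supple weights.
\end{definition}

Condition (i) says that the model is ferromagnetic, and (ii) that it is reflection positive. Condition (iii) says that it is not too cold. For $F\dual$ it says that the original model is not too hot.

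\begin{theorem}\label{thm:massless}
Let $F\in\mathcal U_n$, and let $\mu$ be any periodic state of $F$.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item No symmetry is broken: every tail event is $D$-invariant up to a null set, and $G(x)\to0$ as $|x|\to\infty$.
\item The susceptibility is infinite: $G\ge0$ and $\sum_xG(x)=\infty$.
\end{enumerate}
In particular $G$ does not decay exponentially, nor even as $O(|x|^{-2-\epsilon})$.
\end{theorem}

\begin{theorem}\label{thm:five}
The set $\mathcal U_n$ is open in the space of weights. It is nonempty if and only if $n\ge5$.
\end{theorem}

For $n=5$ a weight has four parameters once $F(0,0,0)=1$, and $\mathcal U_5$ contains a neighborhood of the point
\begin{equation}\label{eq:point}
 F(0,0,1)=0.502,\quad F(0,0,2)=0.058,\quad F(0,1,2)=0.106,\quad F(0,1,3)=0.001 .
\end{equation}

\begin{corollary}[Three phases]
Let $n\ge5$ and $F\in\mathcal U_n$, and consider the periodic states of $F^\beta$. Then $G$ decays exponentially for small $\beta$; it tends to zero without being summable for $\beta$ in an open interval about $1$; and it does not tend to zero for large $\beta$.
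\end{corollary}

\begin{proof}
The middle assertion follows from the two theorems, and the first from Dobrushin's uniqueness theorem. Since $F\dual>0$, the weight $F$ attains its maximum only on constant triples. So the ground states are the $n$ constant configurations, and the last assertion is the standard low temperature theory; see \cite[Chapters 6, 7]{FV}.
\end{proof}

\subsection*{What is left open}
We choose the lattice and the interaction. The five-state Villain and cosine models, and nearest neighbor five-state models on the square lattice, are not covered. We treat periodic states only, and we obtain neither a rate of decay in (a) nor the expected Gaussian scaling limit. For $n\le4$, Theorem~\ref{thm:five} says that our criterion is void; it does not exclude a massless phase for every weight.

\section{Backgrounds, duality and reflection positivity}\label{sec:backgrounds}

\subsection{Backgrounds}
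Let $H$ be the graph whose nodes are the sites and the cells, with an edge $(x,\Delta)$ whenever $x$ is a corner of $\Delta$. This is the hexagonal lattice; in particular it is \emph{trivalent}. Its hexagons correspond to the faces, so the planar dual $H^*$ is a triangular lattice whose vertices are the faces. The three faces bordering a cell form a downward triangle of $H^*$. Thus faces and cells, turned upside down, reproduce the geometry of sites and cells.

A \emph{background} $\alpha$ assigns an element $\alpha_{x,\Delta}\in D$ to each edge of $H$. In its presence the cell $\Delta$ \emph{sees} the spin $\alpha_{x,\Delta}s_x$ at the corner $x$, and $F$ is evaluated on what it sees. The Boltzmann weight is unchanged by a gauge transformation
\[
 s_x\mapsto g_xs_x,\qquad \alpha_{x,\Delta}\mapsto g_\Delta\,\alpha_{x,\Delta}\,g_x^{-1},
\]
where $g$ is a $D$-valued function on the nodes. If $\alpha$ is trivial off a finite set, the ratio of the weights with and without $\alpha$ is a local function $R_\alpha$. For a Gibbs state $\mu$ put $\mu^\alpha=R_\alpha\mu$, and let $\langle\alpha\rangle$ be the total mass of this measure. It is a disorder correlator in the sense of \cite{KC}, and is invariant under finitely supported gauge transformations.

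A simple oriented path $\gamma$ in $H^*$ carries two kinds of backgrounds, both trivial on edges it does not cross. For a reflection $r$, the background $r_\gamma$ equals $r$ on each crossed edge. The background $\tau_\gamma$ is translation by $+1$ or $-1$, according as the site of the crossed edge lies to the left or to the right of $\gamma$.

On a torus, multiples of $\tau_\gamma$ for one horizontal and one vertical closed path, the \emph{seams}, represent the $n^2$ principal $A$-bundles. Place the seams half a period from the origin. The \emph{gauged measure} is the normalized sum of the $n^2$ twisted Boltzmann weights, and a \emph{gauged state} is a local limit of gauged measures. It is a Gibbs state. It is translation invariant because seams can be moved by gauge transformations.

\subsection{Kramers-Wannier duality}
As emphasized in \cite{FT}, the dual of the untwisted model is a sum over bundles.

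\begin{lemma}\label{lem:KW}
Suppose $F\dual>0$, and let $\mu$ be a periodic state of $F$. There is a gauged state $\mu\dual$ of $F\dual$, with spins $t_p$ on the faces, such that
\[
 \langle\tau_\gamma\rangle=\mu\dual\bigl(\zeta^{t_q-t_p}\bigr)
\]
for every simple path $\gamma$ from a face $p$ to a face $q$.
\end{lemma}

\begin{proof}
On a torus, expand each factor as $F(s)=\frac1n\sum_{t\in A^3/A}F\dual(t)\zeta^{[s,t]}$. Number the corners of a cell $\Delta$ counterclockwise, and attach $t_i$ to the face opposite $x_i$. The class of $t$ is recorded by the numbers $k_{x_i,\Delta}=t_{i+1}-t_{i+2}$, which sum to zero at $\Delta$. Summation over $s_x$ forces $k$ to sum to zero at the site $x$ as well. Since the edge $(x_i,\Delta)$ separates the faces carrying $t_{i+1}$ and $t_{i+2}$, the surviving $k$ are the closed $A$-valued $1$-cochains on $H^*$. Each is the coboundary of exactly $n$ configurations on the faces, twisted by exactly one of the $n^2$ bundles. We obtain the gauged measure of $F\dual$.

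The background $\tau_\gamma$ multiplies the term $k$ by $\zeta^{\pm(t_q-t_p)}$, and the sign is immaterial by the symmetry $t\mapsto-t$. Now pass to a subsequence of the tori defining $\mu$ along which the gauged measures converge.
\end{proof}

\subsection{Reflection positivity}\label{subsec:RP}
The vertical axis $\ell$ is a mirror of the lattice. It contains the sites $x_k=(0,\sqrt3k)$. It bisects the cell $\Delta_k$ with apex $x_k$, whose left and right base corners we call $b_k,b_k'$. It also bisects the face $p_k$ with bottom vertex $x_k$. Let $\Delta_k'$ be the cell with left base corner $x_k$. The edges
\[
 (b_k',\Delta_k),\quad (x_k,\Delta_k'),\qquad k=1,\dots,m,
\]
are those crossed by a path $\gamma_m$ from $p_0$ to $p_m$, running just to the right of $\ell$. Let $I=\{x_1,\dots,x_m\}$.

\begin{lemma}\label{lem:RP}
Suppose $F$ satisfies \textnormal{(ii)}, and let $\mu$ be a periodic or gauged state. Let $r$ be a reflection and $\alpha=r_{\gamma_m}$. If the event $B$ depends only on the spins in $I$, and $O$ only on those in $\ell\setminus I$, then
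\begin{equation}\label{eq:RP}
 \mu^\alpha(O\cap B)^2\le\mu(O\cap B)\,\mu(O\cap rB).
\end{equation}
\end{lemma}

\begin{proof}
This is the usual Cauchy-Schwarz argument \cite{FILS}. Let $g_c$ be the positive square root of the matrix $F(c,\cdot,\cdot)$. By uniqueness, $g_{dc}(da,dj)=g_c(a,j)$ for all $d\in D$. Hence
\begin{equation}\label{eq:split}
 F(c,a,d^{-1}a')=\sum_{j\in A}g_c(a,j)\,g_{dc}(a',dj).
\end{equation}

Cut the torus along the two circles fixed by the mirror, and split each bisected cell by \eqref{eq:split} with $d=1$. The data on a circle are its spins $c$ and one index $j$ for each bisected cell. Fix the data $(c,j)$ on $\ell$, and sum over the spins inside the left half. The result is a real function $\Psi(c,j)$ of the data on the second circle. By symmetry the right half gives the same function. The total weight of configurations equal to $c$ on $\ell$ is therefore
\[
 Z(c)=\sum_j\bigl\langle\Psi(c,j),\Psi(c,j)\bigr\rangle ,
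\]
with the standard inner product.

The gauged measure has the same form. Its horizontal seam translates the apex spins of one row of cells, which respects the mirror, so we let $\Psi$ depend on that translation as well. Run its vertical seam beside the second circle, as $\gamma_m$ runs beside $\ell$. By \eqref{eq:split} this seam translates all data on that circle, as seen from one half. The sum of the $n$ translations is $n$ times an orthogonal projection, so it replaces the inner product by another positive semidefinite form.

In either case \eqref{eq:split} with $d=r$ shows that in the background $\alpha$ the weight becomes
\[
 Z^\alpha(c)=\sum_j\bigl\langle\Psi(c,j),\Psi(r_Ic,r_Ij)\bigr\rangle\le\sqrt{Z(c)\,Z(r_Ic)},
\]
where $r_I$ applies $r$ at the positions $1,\dots,m$. Sum over $c\in O\cap B$ and use Cauchy-Schwarz again. This proves \eqref{eq:RP} on tori, and so in the limit for local events $O$. Since $R_\alpha$ is bounded, the general case follows by approximation in measure.
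\end{proof}

\section{The clusters of a reflection}\label{sec:clusters}

In this section $F$ satisfies (i), and $r=r_a$ is a reflection.

\subsection{Construction}
Given $s\in A^3$, reflect its entries where necessary so that $f_a\ge0$ on all three. Let $W_0$ be the value of $F$ on the resulting triple, and $W_i$ its value after reflecting the $i^{\rm th}$ entry. Reflecting two entries has the same effect on $F$ as reflecting the third. Condition (i) thus gives
\begin{equation}\label{eq:ferro}
 W_0+W_k\ge W_i+W_j,\qquad \{i,j,k\}=\{1,2,3\},
\end{equation}
with equality exactly when $s_i$ or $s_j$ is fixed by $r$. Adding two of these inequalities shows $W_0\ge W_i$. So $W=\min(W_1,W_2,W_3)$ equals $\uF_a(s)$. Define
\[
 c_\emptyset=W,\qquad c_{\{i,j\}}=W_k-W,\qquad c_{\{1,2,3\}}=W_0-W_1-W_2-W_3+2W .
\]
These numbers are nonnegative and depend only on the $r$-orbits of the entries. If no entry is fixed, then $c_{\{1,2,3\}}>0$. If $s_3$ is fixed, then $W_3=W_0\ge W_1=W_2$, and $c_J=0$ for every $J$ containing $3$.

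Put $w_r(s,J)=c_J$ if the entries indexed by $J$ lie on one side of $r$, and $w_r(s,J)=0$ otherwise. By inspection,
\begin{equation}\label{eq:ES}
 F(s)=\sum_Jw_r(s,J),\qquad w_r(s,\emptyset)=\uF_a(s)>0 .
\end{equation}

Now sample spins from a Gibbs state $\mu$. Independently in each cell $\Delta$, choose $J$ with probability $w_r(s,J)/F(s)$, and declare \emph{open} the edges from $\Delta$ to its corners in $J$. This gives a random subgraph $\omega$ of $H$, and we write $\PP$ for the joint law of $(s,\omega)$. A cell with $J=\emptyset$ is \emph{closed}. A \emph{cluster} is a component of $\omega$. Unless it is a single node, all its spins lie on one side of $r$. A \emph{dual cluster} is a component of the subgraph of $H^*$ which crosses no open edge. We write $\leftrightarrow$ and $\dc$ for the two kinds of connection.

\begin{remark}[Surgery]\label{rem:surgery}
The same recipe, applied to the spins which the cells see, extends $\mu^\alpha$ to a measure $\PP^\alpha$. Given everything outside a large finite region, $\PP$ and $\PP^\alpha$ are the products of their factors $w_r$ times a \emph{common} constant. This has three consequences.
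\begin{enumerate}[label=\textnormal{(S\arabic*)}]
\item Suppose an injection from an event $E$ to configurations in the background $\alpha$ changes finitely many spins and preserves every factor $w_r$. Then its image has $\PP^\alpha$-mass $\PP(E)$.
\item A finite modification which keeps all factors positive carries events of positive probability to events of positive probability. Closing finitely many cells is an example.
\item Condition on $\omega$, on the $r$-orbits of all spins, and on the spins in infinite clusters. Then the sides of the finite clusters are independent fair coins, fixed spins excepted.
\end{enumerate}
The first holds equally if different cells are expanded using different reflections.
\end{remark}

We also use the counting theorem of Burton and Keane \cite{BK}, in the form found in \cite{BLPS}:
\begin{equation}\label{eq:BK}
\parbox{.82\textwidth}{In a translation invariant random subgraph of $H$ or $H^*$, almost surely no component can be cut into three or more infinite pieces by deleting a finite set.}
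\end{equation}

\subsection{Clusters and correlators}
Connections bound the order correlator from below, and dual connections bound the disorder correlator.

\begin{lemma}\label{lem:G}
In a periodic state $\mu\bigl(f_a(s_0)f_a(s_x)\bigr)=\frac12G(x)$, and $G(x)\ge c\,\PP(0\leftrightarrow x)$ for a constant $c>0$.
\end{lemma}

\begin{proof}
Translation by $1\in A$ multiplies $\zeta^{s_0+s_x}$ by $\zeta^2\ne1$, so that function has mean zero. The identity follows. On a torus every cluster can be reflected separately, so the mean of $f_a(s_0)f_a(s_x)$ is the mean of $|f_a(s_0)f_a(s_x)|\,1_{0\leftrightarrow x}$. For $x\neq0$ this is at least a constant times the probability of a connection within any given box. Let first the torus and then the box grow.
\end{proof}

\begin{lemma}\label{lem:dualconn}
Let $\gamma$ be a simple path from $p$ to $q$ and $\alpha=r_\gamma$. If $O$ is a tail event of the spins, then $\PP(O\cap\{p\dc q\})\le\mu^\alpha(O)$.
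\end{lemma}

\begin{proof}
Choose, as a function of $\omega$, a simple path $\gamma'$ from $p$ to $q$ crossing no open edge. The edges crossed by exactly one of $\gamma,\gamma'$ form the boundary of a finite set $X$ of nodes of $H$. Apply $r$ to the spins at the sites of $X$, and keep $\omega$. This map is injective and preserves $O$.

An open edge is crossed by $\gamma$ if and only if exactly one of its ends lies in $X$. So along its open edges a cell now sees, in the background $\alpha$, either all of the old spins or all of their reflections. Along the other edges the $r$-orbit is unchanged. Every factor $w_r$ is preserved, and (S1) applies.
\end{proof}

\subsection{Two neighboring reflections}

\begin{lemma}\label{lem:coupling}
Suppose $F$ also satisfies \textnormal{(iii)}, and let $j$ be an integer. Given the spins, the graphs $\omega$ for $r_{j-1/2}$ and $\omega'$ for $r_{j+1/2}$ can be coupled so that no edge $(x,\Delta)$ with $s_x=j$ is open in both.
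\end{lemma}

\begin{proof}
By the symmetry of $F$ we may take $j=0$. We couple independently in each cell. If the triple $s$ is contested, then by \eqref{eq:ES} and (iii) the probabilities that the cell is closed in $\omega$ and in $\omega'$ add up to more than $1$. Arrange that it is always closed in at least one of them.

Suppose that $s$ contains $0$ and is not contested. Then it has exactly one zero. The sides containing $0$ for the two reflections are
\[
 \{0,1,\dots,\lfloor n/2\rfloor-1\}\qquad\text{and}\qquad\{0,-1,\dots,-\lfloor n/2\rfloor+1\}.
\]
For the edge at the zero spin to be open in both graphs, each of these sets would have to contain a nonzero entry of $s$, which would make $s$ contested. So any coupling serves in the remaining cells.
\end{proof}

\section{Absence of order}\label{sec:order}

Throughout this section $F$ is supple. In a translation invariant state the magnetization along the mirror,
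\[
 M=\lim_{m\to\infty}\frac1m\sum_{k=1}^m\zeta^{s_{x_k}},
\]
exists almost surely, as does the corresponding average $\bar f_a$ of $f_a(s_{x_k})$. We first show that a broken reflection forces its clusters to encircle everything.

\begin{proposition}\label{prop:cycles}
Let $\mu$ be a periodic or gauged state, let $\omega$ be the graph for $r=r_a$, and let $O=\{\bar f_a>0\}$. Almost surely on $O$:
\begin{enumerate}[label=\textnormal{(\arabic*)}]
\item there is an infinite cluster on the side $\{f_a>0\}$;
\item every bounded set is surrounded by an open cycle.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Consider the contribution of the finite clusters to $\frac1m\sum_{k\le m}f_a(s_{x_k})$. By (S3) its second moment is at most
\[
 \frac1{m^2}\sum_{k,l\le m}\PP(x_k\text{ and }x_l\text{ lie in the same finite cluster}),
\]
which tends to zero. So a positive limit must come from infinite clusters on the positive side.

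(2) Let $B_m=\{\sum_{k\le m}f_a(s_{x_k})>0\}$. Then $\mu(O\setminus B_m)\to0$, and $rB_m$ is disjoint from $B_m$. The event $O$ does not depend on the spins in $I$. Apply Lemma~\ref{lem:dualconn}, and then Lemma~\ref{lem:RP} to $B_m$ and to its complement:
\begin{equation}\label{eq:nodisorder}
 \PP\bigl(O\cap\{p_0\dc p_m\}\bigr)\le\mu^{r_{\gamma_m}}(O)\le2\sqrt{\mu(O\setminus B_m)}\longrightarrow0 .
\end{equation}

Next, there is at most one infinite dual cluster. Their number is translation invariant, so it agrees almost surely with a tail function. By (S2) it is then almost surely unchanged when finitely many cells are closed. Closing all cells in a large box merges the dual clusters which meet the box, so the number is $0$, $1$ or $\infty$. In the last case the same operation contradicts \eqref{eq:BK}.

Let $E_k$ be the event that $O$ occurs and $p_k$ lies in an infinite dual cluster. The $E_k$ are vertical translates of each other, so the mean ergodic theorem gives $\limsup_m\PP(E_0\cap E_m)\ge\PP(E_0)^2$. By uniqueness and \eqref{eq:nodisorder}, $\PP(E_0)=0$. Any infinite dual cluster can be joined to $p_0$ by closing finitely many cells. Hence on $O$ all dual clusters are finite. The union of those meeting a given box is a finite set of hexagons, and its outer boundary is the desired cycle.
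\end{proof}

Since $r_{a+n/2}=r_a$ and $f_{a+n/2}=-f_a$, the proposition holds also with the signs reversed.

\begin{proposition}\label{prop:M}
In every periodic or gauged state of a supple weight, $M=0$ almost surely.
\end{proposition}

\begin{proof}
Where $M\ne0$, write $M=|M|e^{2\pi i\varphi/n}$ with $0\le\varphi<n$. Let $a<\varphi<a'$ be the nearest points of $\frac12\ZZ$ strictly below and strictly above $\varphi$. If the proposition fails, some pair $(a,a')$ occurs with positive probability. Fix such a pair. When it occurs,
\[
 \bar f_a=|M|\sin\frac{2\pi(\varphi-a)}n>0,\qquad \bar f_{a'}=|M|\sin\frac{2\pi(\varphi-a')}n<0 .
\]
The sides $S=\{f_a>0\}$ and $S'=\{f_{a'}<0\}$ consist of the integers in $(a,a+\frac n2)$ and in $(a'-\frac n2,a')$. Their intersection in $A$ consists of the integers in $(a,a')$. It is empty unless $(a,a')=(j-\frac12,j+\frac12)$ for an integer $j$, and then it is $\{j\}$. Couple the graphs $\omega,\omega'$ for $r_a,r_{a'}$ by Lemma~\ref{lem:coupling} in this last case, and arbitrarily otherwise.

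By Proposition~\ref{prop:cycles} there is an infinite simple path in $\omega$ with spins in $S$, an infinite simple path in $\omega'$ with spins in $S'$, and a cycle of $\omega$ strictly surrounding both starting points. The cycle meets the first path, so its spins lie in $S$. It also meets the second path, at a node where each of them uses two edges. Since $H$ is trivalent, they share an edge $(x,\Delta)$. That edge is open in both graphs and has $s_x\in S\cap S'$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:massless}\textnormal{(a)}]
Fix a reflection $r=r_a$. We show that all its clusters are finite.

First, at most two infinite clusters lie on a given side $S$. Otherwise, with positive probability three of them meet the set $V$ of corners of some finite connected family of cells. Change each spin of $V$ which is not in $S$ to a fixed element of $S$. Among the cells meeting $V$, open fully those whose three spins now lie in $S$. Close any other cell in which a spin was changed; it had at most one spin in $S$, so no edge on the side $S$ is lost. All factors remain positive, and the three clusters have been joined by finitely many edges. This contradicts (S2) and \eqref{eq:BK}.

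So there are at most four infinite clusters. Let $\theta$ be the probability that a site lies in one. By Cauchy-Schwarz and Lemma~\ref{lem:G},
\[
 \frac{\theta^2}4\le\frac1{m^2}\sum_{k,l\le m}\PP(x_k\leftrightarrow x_l)\le\frac1c\,\EE\,\Bigl|\frac1m\sum_{k\le m}\zeta^{s_{x_k}}\Bigr|^2 .
\]
The right side tends to zero by Proposition~\ref{prop:M}. Hence $\theta=0$.

Now (S3) gives $0\le\frac12G(x)\le\PP(0\leftrightarrow x)\to0$. Moreover, given $\omega$ and the $r$-orbits, a tail event of the spins is a tail event of independent fair coins. It has conditional probability $0$ or $1$, and $r$ preserves the conditional law. So the event is $r$-invariant up to a null set. The reflections generate $D$.
\end{proof}

\section{Absence of disorder}\label{sec:disorder}

If correlations are summable, the clusters are small, and a reflection can be inserted along a long path at bounded cost. A translation of $A$ is a product of two reflections, which we insert along two well separated paths.

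\begin{proposition}\label{prop:disorder}
Suppose $F$ satisfies \textnormal{(i)}, and $\sum_xG(x)<\infty$ in a periodic state $\mu$. Then there is $c'>0$ and, for each $m\ge1$, a simple path $\gamma$ from $p_0$ to $p_m$ with $\langle\tau_\gamma\rangle\ge c'$.
\end{proposition}

\begin{proof}
Let $r=r_0$ and $r'=r_{1/2}$, so that $r'r(s)=s+1$. Sample their graphs $\omega,\omega'$ independently given the spins. By Lemma~\ref{lem:G}, in either graph the cluster of a site contains a finite expected number of sites.

Let $\gamma^-$ leave $p_0$ by the step $(-1,0)$, take $m$ steps $(-\frac12,\frac{\sqrt3}2)$, then $m$ steps $(\frac12,\frac{\sqrt3}2)$, and reach $p_m$ by the step $(1,0)$. Let $\gamma^+$ be its mirror image. The edges crossed by $\gamma^-$ belong to cells centered strictly to the left of $\ell$, and those crossed by $\gamma^+$ to cells strictly to the right. There is an absolute constant $C$ such that, for each $j$, at most $C$ crossed edges have their site at a distance in $[j,j+1)$ from $\ell$.

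Let $\eta$ agree with $\omega$ on cells centered on or to the left of $\ell$, and with $\omega'$ on the others. Let $E$ be the event that every cluster of $\eta$ containing an edge crossed by $\gamma^-$ or $\gamma^+$ is finite, with all its sites at distance greater than $2$ from $\ell$. We claim that $\PP(E)$ is bounded below uniformly in $m$.

A cluster which contains a site at distance at least $j$ from $\ell$, and which is infinite or comes within distance $2$ of $\ell$, has at least $j-2$ sites. The probability of this is summable in $j$. So there is $K$, independent of $m$, for which the following holds with probability at least $\frac12$: no crossed edge whose site is at distance at least $K$ lies in such a cluster, of $\omega$ on the left or of $\omega'$ on the right. This event persists when cells are closed. At most $CK$ cells own the remaining crossed edges. Given the spins and all other cells, each of them is closed with probability at least $\rho=\min F/\max F$. Hence $\PP(E)\ge\frac12\rho^{CK}=:c'$.

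Let $\alpha$ be the background equal to $r$ along $\gamma^-$ and to $r'$ along $\gamma^+$. Let $X$ be the set of nodes enclosed by the two paths. On $E$, apply $r$ to those sites of $X$ whose cluster is crossed by $\gamma^-$, and $r'$ to those whose cluster is crossed by $\gamma^+$. These clusters keep away from $\ell$. So none is crossed by both paths, and every cell is affected only by the reflection used to expand it. As in Lemma~\ref{lem:dualconn}, each factor $w_r$ or $w_{r'}$, evaluated on the new spins in the background $\alpha$, keeps its old value. By (S1), $\langle\alpha\rangle\ge\PP(E)$.

Finally, make the gauge transformation equal to $r$ on $X$. It removes the background from $\gamma^-$. Along $\gamma^+$ it leaves $r'r$ where the site lies in $X$, and $rr'$ where the cell does. This is $\tau_{\gamma^+}$. So $\langle\tau_{\gamma^+}\rangle=\langle\alpha\rangle\ge c'$.
\end{proof}

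\begin{proof}[Proof of Theorem~\ref{thm:massless}\textnormal{(b)}]
Lemma~\ref{lem:G} gives $G\ge0$. If $G$ were summable, Proposition~\ref{prop:disorder} and Lemma~\ref{lem:KW} would give a gauged state of $F\dual$ with $\mu\dual(\zeta^{t_{p_m}-t_{p_0}})\ge c'$ for all $m$. The faces $p_k$ are the consecutive sites of the dual model along its mirror. The dual magnetization would therefore satisfy $\mu\dual(|M|^2)\ge c'$. Since $F\dual$ is supple, this contradicts Proposition~\ref{prop:M}.
\end{proof}

\section{Supple weights with supple duals}\label{sec:examples}

We prove Theorem~\ref{thm:five}. Openness is clear: positivity and Definition~\ref{def:supple} amount to finitely many strict inequalities between continuous functions of $F$, and \eqref{eq:dual} is linear.

\subsection{Five states}
The symmetries have five orbits on $A^3/A$: the class of constant triples, and four orbits of size six. Normalize $F(0,0,0)=1$ and write
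\[
 y=F(0,0,1),\qquad z=F(0,0,2),\qquad u=F(0,1,2),\qquad v=F(0,1,3).
\]
The circular distances among the three spins are $(0,1,1)$, $(0,2,2)$, $(1,1,2)$ and $(1,2,2)$, respectively.

\begin{lemma}\label{lem:box}
$F$ is supple whenever
\begin{equation}\label{eq:box}
 0.501<y<0.503,\quad 0.057<z<0.059,\quad 0.105<u<0.107,\quad 0<v<0.002 .
\end{equation}
\end{lemma}

\begin{proof}
All reflections are conjugate, so for (i) we take $r=r_{1/2}$. It exchanges $0\leftrightarrow1$ and $-1\leftrightarrow2$, and fixes $-2$. One side is $\{0,-1\}$. The cases of \eqref{eq:ferro} which must be strict are these:
\[
\begin{array}{c|c|l}
 s&(W_0;W_1,W_2,W_3)&\text{requirement}\\ \hline
 (0,0,0)&(1;y,y,y)&1>y\\
 (0,0,-1)&(y;u,u,z)&y+z>2u,\quad y>z\\
 (0,-1,-1)&(y;z,v,v)&y+z>2v,\quad y>z\\
 (-1,-1,-1)&(1;z,z,z)&1>z\\
 (0,0,-2)&(z;v,v,z)&z>v\\
 (0,-1,-2)&(u;v,v,u)&u>v\\
 (-1,-1,-2)&(y;u,u,y)&y>u
\end{array}
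\]
All hold on \eqref{eq:box}.

For (ii), split functions on $A$ into odd and even ones. The odd block, and the Schur complement of the entry $F(0,0,0)$ in the even block, are
\[
 \begin{pmatrix}y-u&u-v\\u-v&z-v\end{pmatrix},\qquad
 \begin{pmatrix}y+u-2y^2&u+v-2yz\\u+v-2yz&z+v-2z^2\end{pmatrix}.
\]
In the first, the diagonal entries exceed $0.39$ and $0.05$, and the off-diagonal entry lies in $(0,0.11)$. In the second, they exceed $0.1$ and $0.05$, and it lies in $(0,0.06)$. Both are positive definite.

For (iii), the contested triples up to order and sign are $(0,0,0)$, $(0,0,1)$, $(0,0,2)$ and $(0,-1,1)$. The first requires $2y>1$. For the second and third $\uF_{1/2}(s)=F(s)$, because $z<u<y<1$. For the last $\uF_{\pm1/2}(s)=z$, so we need $2z>u$. Both inequalities hold on \eqref{eq:box}.
\end{proof}

Let $\phi=(\sqrt5+1)/2$ and $\psi=(\sqrt5-1)/2$, so that $2\cos\frac{2\pi}5=\psi$ and $2\cos\frac{4\pi}5=-\phi$. Summing the characters in \eqref{eq:dual} over each orbit gives
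\[
 5\begin{pmatrix}F\dual(0,0,0)\\F\dual(0,0,1)\\F\dual(0,0,2)\\F\dual(0,1,2)\\F\dual(0,1,3)\end{pmatrix}
 =\begin{pmatrix}
 1&6&6&6&6\\
 1&2\phi&-2\psi&-\psi^2&-\phi^2\\
 1&-2\psi&2\phi&-\phi^2&-\psi^2\\
 1&-\psi^2&-\phi^2&-2\psi&2\phi\\
 1&-\phi^2&-\psi^2&2\phi&-2\psi
 \end{pmatrix}
 \begin{pmatrix}1\\y\\z\\u\\v\end{pmatrix}.
\]
At the point \eqref{eq:point} the right side is $(5.002,\ 2.50971,\ 0.28929,\ 0.52862,\ 0.00538)$ to five decimal places. After normalization the dual parameters are
\[
 (0.50174,\ 0.05784,\ 0.10568,\ 0.00108),
\]
with error less than $10^{-5}$. The point and its dual both lie in \eqref{eq:box}. Hence $\mathcal U_5$ is nonempty.

\begin{example}[Pair interactions]
Add a vertex at the center of each cell and join it to the three corners. This gives a periodic planar lattice. For spin differences $0,\pm1,\pm2$, give the new edges weights $1,b,\epsilon$ and the old edges weights $1,b',c'$. Summation over the central spins produces a weight $F$. At $\epsilon=0$ it has
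\[
 y=\frac{b'^2(b+b^2)}{1+2b^3},\qquad z=\frac{c'^2b^3}{1+2b^3},\qquad u=\frac{b'^2c'b^2}{1+2b^3},\qquad v=0 .
\]
For $(b,b',c')=(0.84,\,0.8425,\,0.4625)$ these are $(0.50200,\,0.05801,\,0.10599,\,0)$, and the dual parameters are $(0.50286,\,0.05799,\,0.10515,\,0.00132)$. So $F\in\mathcal U_5$ for all small $\epsilon>0$. Theorem~\ref{thm:massless} thus applies, at the original sites, to an open set of nearest neighbor five-state ferromagnets on this lattice. These edge weights decrease with distance, but they are not positive definite, so they are not admissible in the sense of \cite{FT}.
\end{example}

\subsection{Six or more states}
Let $n\ge6$. For $s\in\ZZ^3$ put
\[
 N(s)=\sum_is_i^2-\sum_{i<j}s_is_j,\qquad g(s)=\lambda^{N(s)},\qquad \lambda=\exp\Bigl(-\frac{2\pi}{\sqrt3\,n}\Bigr)>0.546 .
\]
The function $g$ descends to $\ZZ^3/\ZZ$. Let $\Gamma$ be its sum along the fibers of $\ZZ^3/\ZZ\to A^3/A$. Let $\delta$ be the indicator of the constant triples, and set
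\[
 F=\Gamma+\epsilon\,(1+n\delta),\qquad \epsilon=\frac1{12(n-1)} .
\]
We have $g(0,a,b)=e^{-\pi Q(a,b)}$, where the form $Q=\frac2{\sqrt3\,n}(a^2-ab+b^2)$ has determinant $n^{-2}$. Poisson summation gives $\Gamma\dual=\Gamma$. Also $1\dual=n\delta$. So $F\dual=F$, and it suffices to show that $F$ is supple.

A Gaussian integral shows that, up to a positive constant,
\[
 \Gamma(s)=\int_0^n\vartheta(s_1-t)\,\vartheta(s_2-t)\,\vartheta(s_3-t)\,dt,\qquad \vartheta(t)=\sum_{k\in\ZZ}\lambda^{\frac32(t+kn)^2}.
\]
The periodized Gaussian $\vartheta$ is even and strictly decreasing on $[0,n/2]$. For $\Gamma$, the difference of the two sides of (i) is proportional to
\[
 \int_0^n\bigl[\vartheta(s_1-t)-\vartheta(rs_1-t)\bigr]\bigl[\vartheta(s_2-t)-\vartheta(rs_2-t)\bigr]\,\vartheta(s_3-t)\,dt .
\]
Both brackets are positive on the open half circle containing $s_1,s_2$ and negative on the other half, so the integral is positive. The matrix $\Gamma(0,a,b)$ is a Gram matrix of the translates $\vartheta(a-\cdot)$. These are independent, because no Fourier coefficient of $\vartheta$ vanishes. The term $1+n\delta$ satisfies the non-strict versions of (i) and (ii). So $F$ satisfies both.

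For (iii) we use, with $e=(1,0,0)$,
\begin{equation}\label{eq:AMGM}
 g(s+e)+g(s-e)\ge2\lambda\,g(s),
\end{equation}
which follows from $N(s+e)+N(s-e)=2N(s)+2$. At $s=(0,0,0)$, summing \eqref{eq:AMGM} over the fiber gives
\[
 \uF_{1/2}(s)+\uF_{-1/2}(s)-F(s)\ge(2\lambda-1)\Gamma(s)-(n-1)\epsilon\ge0.092-\tfrac1{12}>0 .
\]

Represent any other contested triple by integers as in \eqref{eq:contested}; in the first case we may assume $1\le b\le n/2$. Define $\underline g_{\pm1/2}$ as before, using the reflections of $\ZZ$. We claim that
\begin{equation}\label{eq:overZ}
 \underline g_{1/2}(s)+\underline g_{-1/2}(s)\ge g(s).
\end{equation}
For $s=(0,0,b)$, applying $r_{1/2}$ to an entry changes $N=b^2$ to $b^2-b+1$ or to $(b-1)^2$. So $\underline g_{1/2}(s)=g(s)$. For $s=(0,-a,b)$, applying $r_{1/2}$ to the second entry lowers $N$ by $(2a+1)(b-1)\ge0$, and applying it to the third lowers $N$ as well. The same holds for $r_{-1/2}$ by symmetry. So $\underline g_{\pm1/2}(s)=\min\bigl(g(s),g(s\pm e)\bigr)$, and \eqref{eq:overZ} follows from \eqref{eq:AMGM}.

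Since $F\ge g+\epsilon$ everywhere and $F(s)=\Gamma(s)+\epsilon$, it remains to show $\Gamma(s)-g(s)<\epsilon$. The other points in the fiber of $s$ are $s+(0,ni,nj)$, and $8k$ of them have $\max(|i|,|j|)=k$. Each such point has an entry of absolute value at least $k(\frac n2+1)$, and hence $N\ge\frac34k^2(\frac n2+1)^2$. The one possible exception is $(0,0,b-n)$, for which $N\ge n^2/4$. As $\lambda^{\frac34(n/2+1)^2}\le e^{-0.68(n+4)}$, we get
\[
 \Gamma(s)-g(s)\le e^{-0.9n}+9e^{-0.68(n+4)} .
\]
For $n=6$ this is less than $0.015<\epsilon=\frac1{60}$. When $n$ increases by one, the bound is multiplied by less than $0.51$, and $\epsilon$ by at least $\frac56$. So $F\in\mathcal U_n$ for all $n\ge6$.

\subsection{Fewer than five states}
Let $n$ be $3$ or $4$, and normalize $F(0,0,0)=1$. Condition (iii) at $(0,0,0)$ requires $y=F(0,0,1)>\frac12$. Let $\kappa(s)$ be the average of $\cos\frac{2\pi(s_i-s_j)}n$ over the three pairs. By \eqref{eq:dual},
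\[
 n\Bigl(F\dual(0,0,1)-\tfrac12F\dual(0,0,0)\Bigr)=\sum_{s\in A^3/A}F(s)\bigl(\kappa(s)-\tfrac12\bigr).
\]
Every nonconstant triple has $\kappa\le\frac13$, and the orbit of $(0,0,1)$ has six elements. So the sum is at most $\frac12-y<0$, and $F\dual$ violates (iii). Hence $\mathcal U_n$ is empty, which completes the proof of Theorem~\ref{thm:five}.\qed

\begin{remark}
For $n=4$ the two requirements just touch. If we allow equality and vanishing weights, the only solution has $y=\frac12$ and $F=0$ on all other nonconstant orbits. This is the Lipschitz height function modulo $4$ with edge weight $1/\sqrt2$, the endpoint of the rough regime found in \cite{GL}. The free field heuristic of \cite{JKKN} predicts the same picture. There the vortex and the $n$-fold anisotropy have scaling dimensions with product $n^2/4$. Both can exceed $2$ precisely when $n\ge5$, and for $n=4$ the window shrinks to a point.
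\end{remark}

\end{document}
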